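\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}\def\N{{\mathbb N}}\def\E{{\mathbb E}}
\def\G{{\mathbb G}}\def\W{{\mathbb W}}\def\e{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\begin{document}
\title[Birkhoff coordinates without regularity]{On Birkhoff coordinates without regularity and white noise for the Benjamin--Ono equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove every regularity assumption from the construction of Birkhoff coordinates for the periodic Benjamin--Ono equation. In the Galilean frame where the spectrum of the Lax operator starts at zero, the set of all solutions has compact closure in the space--time distributions. The Birkhoff map extends to a homeomorphism from this closure onto a compactification of the space of \emph{all} complex sequences. As an application, we show that white noise has Birkhoff coordinates, that they are independent Gaussian variables, and that white noise is invariant under a renormalized Benjamin--Ono flow. This solves a problem posed by Tzvetkov. The proofs use a Lax operator attached to an arbitrary probability measure on the circle and an integration by parts on the finite gap manifolds.
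\end{abstract}

\keywords{Benjamin--Ono equation, Birkhoff map, Lax operator, Dirichlet spaces, white noise}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns real valued solutions of the periodic Benjamin--Ono (BO) equation
\begin{equation}\label{BO}
\partial_tu=H\partial_x^2u-\partial_x(u^2),\qquad x\in\T:=\R/2\pi\Z,\quad t\in\R,
\end{equation}
where $H$ is the Hilbert transform. The equation is globally well posed in the space $L^2_{r,0}$ of real square integrable functions with mean zero \cite{Mol}. Its Lax operator $L_u=D-T_u$ acts on the Hardy space $L^2_+$ and has simple eigenvalues $\lambda_0<\lambda_1<\cdots$, with normalized eigenfunctions $f_0,f_1,\dots$ and gaps $\gamma_n=\lambda_n-\lambda_{n-1}-1\ge0$.

G\'erard and Kappeler \cite{GK} constructed Birkhoff coordinates for \eqref{BO}. These form a homeomorphism $\Phi:u\mapsto(\zeta_n(u))_{n\ge1}$ from $L^2_{r,0}$ onto the space $h^{1/2}_+$ of sequences with $\sum n|\zeta_n|^2<\infty$. One has $|\zeta_n|^2=\gamma_n$, and the flow rotates each $\zeta_n$ at constant speed. The map $\Phi$ was extended to $H^s_{r,0}$, $s>-1/2$, in \cite{GKT}, where \eqref{BO} is also shown to be ill posed in $H^{-1/2}_{r,0}$. The furthest extension known to us is due to G\'erard and Topalov \cite{GT}. Its domain is $H^{-1/2,\sqrt{\log}}_{r,0}$ and its range is given by $\sum\log(1+n)|\zeta_n|^2<\infty$.

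We show that no condition on the sequence is needed, provided that points of phase space are regarded as solutions rather than as initial data. The statement involves three spaces.

For $u\in L^2_{r,0}$ let $u(t,x)$ be the solution issued from $u$, and put
$$U_u(t,x):=u(t,x-2\lambda_0(u)t).$$
Thus $U_u+\lambda_0(u)$ is the Galilean transform of the solution whose lowest Lax eigenvalue is $0$. Let $\mathcal S$ be the closure of $\{U_u:u\in L^2_{r,0}\}$ in $\mathcal D'(\R\times\T)$. We view $L^2_{r,0}$ as a subset of $\mathcal S$ through $u\mapsto U_u$.

Next, compactify $\C$ by a circle of points $\infty e^{i\varphi}$. Let $\mathcal Z$ be the union of $\C^\N$ and of the finite sequences $(\zeta_1,\dots,\zeta_N)$, $N\ge1$, whose last entry, and no other, lies at infinity. We say that $\zeta^{(j)}\to\zeta$ if, for every index $n$ of $\zeta$, the entry $\zeta^{(j)}_n$ is eventually defined and tends to $\zeta_n$. This makes $\mathcal Z$ a compact metrizable space which induces the product topology on $\C^\N$.

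Finally, $\mathcal M$ is the compact space of probability measures on $\T$ with the topology of weak convergence. We set $d\mu_u:=|f_0(x,u)|^2dx/2\pi$.

\begin{theorem}\label{main}
The space $\mathcal S$ is compact, and the Birkhoff map extends uniquely to a homeomorphism
$$\Phi:\mathcal S\to\mathcal Z,\qquad U\mapsto(\zeta_n(U))_n .$$
It has the following properties.\\
(S1) For $U\in\mathcal S$ and $t,y\in\R$,
$$\zeta_n\big(U(\cdot+t,\cdot+y)\big)=e^{i(t\Omega_n+ny)}\zeta_n(U),\qquad \Omega_n:=n^2+2\sum_{k<n}(n-k)|\zeta_k|^2 .$$
(S2) The map $u\mapsto\mu_u$ extends to a homeomorphism $\mathcal S\to\mathcal M$. The length of the sequence $\Phi(U)$ is the number of points in the support of the corresponding measure.\\
(S3) For $U\in\mathcal S$, $k\ge1$ and $\chi\in C_c^\infty(\R)$, the $k$th Fourier coefficient of $U$ in $x$ satisfies
$$|\langle\widehat U(\cdot,k),\chi\rangle|\le\frac1{2k}\int_\R\big(|\chi|+|\chi'|+|\chi''|\big)\,dt .$$
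\end{theorem}

\begin{remark}
(i) Neither side can be enlarged: every complex sequence occurs, and every distributional limit of the solutions $U_u$ has coordinates, which determine it.\\
(ii) By density and continuity, the solutions of \cite{GKT} and \cite{GT} belong to $\mathcal S$ after the change of frame, and they keep their coordinates. Since $\lambda_0=-\sum|\zeta_n|^2$, the change of frame can be undone continuously on all of $\ell^2$.\\
(iii) The topology of $\mathcal S$ is weaker than the Sobolev topologies. Theorem \ref{main} therefore does not reprove the norm continuity established in those papers, and we claim no differentiability on $\mathcal S$. The elements of $\mathcal S$ are solutions in the sense that they are limits of smooth ones.
\end{remark}

Our application concerns white noise, which almost surely lies outside $H^{-1/2}$. Fix $\sigma>0$, and let $(X_n)_{n\ge1}$ be independent standard complex Gaussian variables, $\E|X_n|^2=1$. Denote by $\W$ the law of $\xi=2\sigma\,{\rm Re}\sum_{n\ge1}X_ne^{inx}$ and by $\G$ the law of $(\sigma X_n/\sqrt n)_{n\ge1}$ on $\C^\N$. Let $\xi_N$ be the $N$th partial Fourier sum of $\xi$, and put
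$$c_N:=\sigma^2\sum_{n=1}^N\frac1n,\qquad \Lambda(\zeta):=-\sum_{n=1}^\infty\Big(|\zeta_n|^2-\frac{\sigma^2}n\Big).$$
The last series converges $\G$--almost surely, since its terms are independent, centered, and have summable variances.

\begin{theorem}\label{noise}
For $\W$--almost every $\xi$ the limit $\Phi(\xi):=\lim_N\Phi(\xi_N)$ exists in $\C^\N$, and $\lambda_0(\xi_N)+c_N\to\Lambda(\Phi(\xi))$. The map $\xi\mapsto\Phi(\xi)$ is one to one on a set of full measure and carries $\W$ to $\G$.
\end{theorem}

\begin{theorem}\label{flow}
For $\W$--almost every $\xi$, the solutions of \eqref{BO} with initial data $\xi_N$, evaluated at $(t,x+2c_Nt)$, converge in $\mathcal D'(\R\times\T)$. The limit $t\mapsto\mathcal T_t\xi$ belongs to $C(\R,H^s)$ for every $s<-1/2$, and $\mathcal T_0\xi=\xi$. Each $\mathcal T_t$ preserves $\W$. For any $t,t'$, almost surely,
$$\zeta_n(\mathcal T_t\xi)=e^{it(\Omega_n+2n\Lambda)}\zeta_n(\xi)\quad\forall\,n\ge1,\qquad \mathcal T_{t'}\mathcal T_t\xi=\mathcal T_{t+t'}\xi .$$
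If $\xi_N$ is replaced by the finite gap potential with coordinates $(\zeta_1(\xi),\dots,\zeta_N(\xi),0,\dots)$, the solutions converge to the same limit in $C([-T,T],H^s)$, in probability, for all $T>0$ and $s<-1/2$.
\end{theorem}

\begin{remark}
(i) The diverging translation is necessary. Without it, the finite gap solutions of Theorem \ref{flow} tend to $0$ in $\mathcal D'$, in probability, by the Riemann--Lebesgue lemma.\\
(ii) Mollified data have the same limit, see Remark \ref{mollify}. For truncated or mollified data we prove convergence in $\mathcal D'$ only.\\
(iii) Under $\G$, the sum $\sigma^{-2}\sum_{n\le N}|\zeta_n|^2$ is distributed as the maximum of $N$ independent standard exponential variables. Hence $-\sigma^{-2}\lambda_0(\xi_N)-\log N$ converges almost surely to a standard Gumbel variable.
\end{remark}

\medskip\noindent
{\em Outline of the proofs:} In Section \ref{finitegap} we express the matrix $M$ of the backward shift in the basis $(f_n)$ through the angles and the differences $\lambda_n-\lambda_0$. The expression remains meaningful when $\sum\gamma_n$ diverges. In Section \ref{measures} we divide by the ground state. This turns the quadratic form of $L_u-\lambda_0$ into a Dirichlet form which depends only on $\mu_u$, and whose spectral data are continuous on all of $\mathcal M$.

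Theorem \ref{main} is proved in Section \ref{proofmain}. The Fourier coefficients of $U_u$ are traces $\Tr(E_tM)^k$, which extend to ${\rm Im}\,t>0$ with bounds independent of $u$. The gaps are recovered from these traces through a Newton polygon.

For white noise we begin with the inverse problem and draw the coordinates from $\G$. Section \ref{renormalization} gives a deterministic criterion for the convergence of renormalized Lax operators. In Section \ref{gaussian} we show that random finite gap potentials obey Gaussian integration by parts, up to the projection onto the tangent space of the finite gap manifold. The formula for the BO Hamiltonian forces this projection to be close to a Fourier truncation. The argument is completed in Section \ref{proofnoise}.

\medskip\noindent
{\em Related work:} Another proof of well-posedness for $s>-1/2$, valid also on the line, is due to Killip, Laurens and Vi\c san \cite{KLV}. Invariant measures for \eqref{BO} of higher regularity than $\W$ were studied by Deng, Tzvetkov and Visciglia, see \cite{De}, \cite{DTV}, \cite{Tz}. In \cite[Section 4]{Tz}, Tzvetkov constructed the renormalized rotation of Theorem \ref{flow} on sequence space, with the constants $c_N$, and proved that it preserves $\G$. He left open the problem of extending the Birkhoff map to that setting, so as to solve \eqref{BO} with white noise data. For the KdV equation, the invariance of white noise was proved by Quastel and Valk\'o \cite{QV}, see also \cite{Oh}. For the cubic Schr\"odinger equation it is the subject of a recent preprint of Deya \cite{Dey}, which also builds coordinates of Birkhoff type on the noise.

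Several of our tools come from elsewhere. The operator $E_tM$ is the one in G\'erard's explicit formula \cite{G}, and determinant formulas for finite gap solutions are classical, see \cite{DK}. The matrix in Lemma \ref{matrix} has the shape of Ruijsenaars' dual Lax matrix for the Sutherland system \cite{Ru}. The forms $\mathcal E_\mu$ were introduced by Richter \cite{Ri} as models for two-isometries, and the contractivity of Fej\'er means for them is due to Mashreghi and Ransford \cite{MR}. The correspondence $\mathcal M\simeq\mathcal Z$ is an analogue of Verblunsky's theorem \cite{Si}. Section \ref{renormalization} combines a gauge transform in the spirit of Tao \cite{Tao} with the exponential substitution used by Hairer and Labb\'e \cite{HL} for the Anderson model.

\medskip\noindent
{\em Notation:} We write $z=e^{ix}$, $D=-i\partial_x$, $\langle f|g\rangle=\frac1{2\pi}\int_0^{2\pi}f\bar g\,dx$, and $\|\cdot\|_s$ for the norm of $H^s$, with $\|\cdot\|=\|\cdot\|_0$. A subscript $+$ on a function space indicates that the negative Fourier coefficients vanish. Further, $\Pi$ is the Szeg\H o projector, $T_uf=\Pi(uf)$, $Sf=zf$, and $\mathcal P=\C[z]$. For a matrix $M=(M_{np})_{n,p\ge0}$ we put $M_{<k}=(M_{np})_{0\le n,p<k}$. Constants $C$ may depend on $\sigma$ and $T$, but not on $N$, $R$ or $k$.

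\section{Finite gap potentials}\label{finitegap}

We first list what we use from \cite[Sections 2--4, 7, 8]{GK}. Let $u\in L^2_{r,0}$.

\smallskip\noindent
(F1) The eigenfunctions can be normalized by $\langle1|f_0\rangle>0$ and $\langle f_{n+1}|Sf_n\rangle>0$. Then $\lambda_n$ and $f_n\in H^1_+$ depend continuously on $u$, and $\zeta_n$ is a positive multiple of $y_n:=\langle1|f_n\rangle$. One has $S^*L_uS=L_u+1$, and $M_{np}:=\langle f_p|Sf_n\rangle$ satisfies
\begin{equation}\label{rankone}
(\lambda_p-\lambda_n-1)M_{np}=a_n\overline{y_p},\qquad a_n:=-\langle u|Sf_n\rangle .
\end{equation}
(F2) One has $\lambda_0=-\sum\gamma_n$, $\|\Pi u\|^2=\sum n\gamma_n$, and
$$\mathcal H_\lambda:=\sum_{p\ge0}\frac{|y_p|^2}{\lambda_p+\lambda}=\frac1{\lambda_0+\lambda}\prod_{n\ge1}\Big(1-\frac{\gamma_n}{\lambda_n+\lambda}\Big).$$
If $u\in H^{1/2}$, the BO Hamiltonian is given by
\begin{equation}\label{energy}
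\sum_{n\ge1}n|\widehat u(n)|^2-\frac13\langle u^3|1\rangle=\sum_{n\ge1}n^2\gamma_n-\sum_{n\ge1}\Big(\sum_{k\ge n}\gamma_k\Big)^2 .
\end{equation}
(F3) The flow multiplies $\zeta_n$ by $e^{it\omega_n}$, where $\omega_n=n^2-2\sum_k\min(k,n)\gamma_k=\Omega_n+2n\lambda_0$. The translation $u\mapsto u(\cdot+y)$ multiplies $\zeta_n$ by $e^{iny}$. In particular (S1) holds for $U=U_u$.

\smallskip\noindent
(F4) The set $\mathcal U_N:=\{\gamma_N>0,\ \gamma_n=0\ \forall n>N\}$ consists exactly of the potentials with $\Pi u=-zQ'/Q$, where $Q$ is a polynomial of degree $N$ without zeros in $|z|\le1$ and $Q(0)=1$. Here $Q(z)=\det(1-zM_{<N})$. The map $(\zeta_1,\dots,\zeta_N)$ is a diffeomorphism $\mathcal U_N\to\C^{N-1}\times\C^*$, and on $\mathcal U_N$
$$\omega:=i\sum_{n\ge1}\frac1n\,d\widehat u(n)\wedge d\overline{\widehat u(n)}=i\sum_{n=1}^Nd\zeta_n\wedge d\overline{\zeta_n}.$$

Let $\mathcal O_N\subset\mathcal U_N$ be the subset where $\gamma_1,\dots,\gamma_N$ are all positive. On it we put $\varphi_0=0$ and $\varphi_n=\arg\zeta_n$ for $1\le n\le N$. Since $\Phi$ is a homeomorphism, every $u\in L^2_{r,0}$ is a limit of potentials $u_j\in\mathcal O_{N_j}$ with $N_j\to\infty$.

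Call a sequence $\nu=(\nu_n)_{n\ge0}$ in $[0,\infty]$ {\em admissible} if $\nu_0=0$ and $\nu_{n+1}\ge\nu_n+1$. An example is $\nu_n(u):=\lambda_n(u)-\lambda_0(u)$. When $\nu_{k-1}<\infty$ we set
$$\gamma_k=\nu_k-\nu_{k-1}-1,\qquad \Omega_k=\sum_{n<k}(2\nu_n+1),\qquad \rho_k=\prod_{n<k\le j}\Big(1-\frac1{(\nu_j-\nu_n)^2}\Big)^{1/2},$$
which agrees with the earlier meaning of $\gamma_k$ and $\Omega_k$. When $\nu_n,\nu_p<\infty$ we set
$$\pi_{np}=\prod_{j\ne n,p}\Big(1+\frac1{\nu_j-\nu_p}\Big)\Big(1-\frac1{\nu_j-\nu_n}\Big),\qquad
m_{np}=\begin{cases}\sqrt{\pi_{np}}/(\nu_p-\nu_n),&p\ne n,\\-\sqrt{\pi_{nn}},&p=n.\end{cases}$$
The $j$th factor of $\pi_{np}$ is nonnegative and equals $1+\frac{\nu_p-\nu_n-1}{(\nu_j-\nu_p)(\nu_j-\nu_n)}$. Since $|\nu_j-\nu_n|\ge|j-n|$, the functions $m_{np}$ and $\rho_k$ are continuous under termwise convergence of admissible sequences. Inspection of the factors also gives
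\begin{equation}\label{vanish}
\rho_k>0\iff\gamma_k>0,\qquad\quad m_{np}=0\ \text{ if }p\ne n+1\text{ and }(\gamma_{n+1}=0\text{ or }\gamma_p=0).
\end{equation}

\begin{lemma}\label{matrix}
For $u\in\mathcal O_N$, $0\le n,p<N$ and $1\le k\le N$,
\begin{equation}\label{M}
M_{np}=e^{i(\varphi_{n+1}-\varphi_p)}m_{np},\qquad \det M_{<k}=(-1)^ke^{i\varphi_k}\rho_k .
\end{equation}
Moreover, with $E_t:={\rm diag}\,(e^{it(2\nu_n+1)})$,
\begin{equation}\label{trace}
\widehat{U_u}(t,k)=\Tr(E_tM_{<N})^k\qquad\forall\,k\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
By (F2), for every $J\ge N$,
$$\mathcal H_\lambda=\frac1{\lambda_J+\lambda}\prod_{j<J}\Big(1+\frac1{\lambda_j+\lambda}\Big).$$
The residue of this function at $-\lambda_p$ is $|y_p|^2$. Its derivative at $-\lambda_n-1$ is $-|a_n|^{-2}$, by \eqref{rankone} and $\sum_p|M_{np}|^2=\|Sf_n\|^2=1$. Therefore
$$|a_ny_p|^2=\frac{\nu_J-\nu_n-1}{\nu_J-\nu_p}\prod_{j<J,\,j\ne p}\Big(1+\frac1{\nu_j-\nu_p}\Big)\prod_{j<J,\,j\ne n}\Big(1-\frac1{\nu_j-\nu_n}\Big).$$
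If $n\ne p$, the factor $j=n$ of the first product and the factor $j=p$ of the second both equal $(\nu_p-\nu_n-1)/(\nu_p-\nu_n)$. Letting $J\to\infty$ we obtain $|M_{np}|=|m_{np}|$ in all cases. As $M_{n,n+1}>0$, \eqref{rankone} gives $\arg a_n=\varphi_{n+1}$, and the first formula follows.

By \eqref{rankone} and Cauchy's determinant formula,
$$\det M_{<k}=\prod_{n<k}M_{nn}\prod_{n<p<k}\Big(1-\frac1{(\nu_p-\nu_n)^2}\Big)^{-1},$$
which is the second formula.

By (F4), $\Pi u=-z\partial_z\log\det(1-zM_{<N})=\sum_{k\ge1}z^k\Tr M_{<N}^k$. By (F3), the potential $U_u(t)\in\mathcal O_N$ has the angles $\varphi_n+t\Omega_n$. Since $\Omega_{n+1}-\Omega_n=2\nu_n+1$, its matrix is conjugate to $E_tM_{<N}$. This proves \eqref{trace}.
\end{proof}

\section{The Lax operator of a probability measure}\label{measures}

In this section we attach spectral data to every $\mu\in\mathcal M$ and prove that they are continuous. The local Dirichlet integral of $g\in C^\infty_+$ is
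\begin{equation}\label{local}
\mathcal I[g](x):=\sum_{k\ge1}|S^{*k}g(x)|^2=\frac1{2\pi}\int_0^{2\pi}\frac{|g(y)-g(x)|^2}{|e^{iy}-e^{ix}|^2}\,dy .
\end{equation}
The equality is Parseval's identity for $\frac{g(w)-g(z)}{w-z}=\sum_{k\ge1}w^{k-1}S^{*k}g(z)$. Expanding the squares gives
\begin{equation}\label{localF}
\widehat{\mathcal I[g]}(k)=\sum_{n\ge1}n\,\widehat g(n+k)\overline{\widehat g(n)},\qquad k\ge0 .
\end{equation}
For a finite positive measure $\mu$, let $\langle\cdot|\cdot\rangle_\mu$ be the inner product of $L^2(\mu)$, and let $\mathcal E_\mu$ be the Hermitian form with $\mathcal E_\mu(g,g)=\int\mathcal I[g]\,d\mu$. Then $\mathcal E_\mu(1,g)=0$ and
\begin{equation}\label{increment}
\mathcal E_\mu(zg,zg')=\mathcal E_\mu(g,g')+\langle g|g'\rangle_\mu .
\end{equation}
Any Hermitian form on $\mathcal P$ which satisfies \eqref{increment} is determined by its values at the pairs $(1,z^k)$, $k\ge0$. If $v$ is smooth and real and $f\in C^\infty_+$, then $\langle L_v(fg)|fg'\rangle$ is such a form for $d\mu=|f|^2dx/2\pi$, because $S^*L_vS=L_v+1$.

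Now let $\mu\in\mathcal M$. Denote by $H_\mu$ the closure of $\mathcal P$ in $L^2(\mu)$. Its dimension $N(\mu)\in\N\cup\{\infty\}$ is the number of points in the support of $\mu$. Complete $\mathcal P$ for the norm $(\|g\|_\mu^2+\mathcal E_\mu(g,g))^{1/2}$, and let $J$ be the natural contraction from this completion to $H_\mu$. It need not be injective, but it has dense range. The operator $G_\mu:=JJ^*$ on $H_\mu$ is thus injective, $0\le G_\mu\le1$, and
\begin{equation}\label{variational}
\langle(1-G_\mu)\phi|\phi\rangle_\mu=\inf_{g\in\mathcal P}\big(\|\phi-g\|_\mu^2+\mathcal E_\mu(g,g)\big).
\end{equation}
In particular $G_\mu1=1$. Restricting the infimum to $\deg g<R$ replaces $G_\mu$ by
\begin{equation}\label{galerkin}
G^R_\mu=\sum_{m,n<R}(A^{-1})_{mn}\langle\,\cdot\,|z^n\rangle_\mu\,z^m,
\end{equation}
where $A_{mn}=\langle z^n|z^m\rangle_\mu+\mathcal E_\mu(z^n,z^m)$, $0\le m,n<R$. The matrix $A$ is positive definite and continuous in $\mu$.

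\begin{lemma}\label{fejer}
For all $\mu\in\mathcal M$ and $R\ge1$ one has $0\le G_\mu-G_\mu^R\le1/R$.
\end{lemma}

\begin{proof}
For $g\in\mathcal P$ let $g_R=\sum_{j<R}(1-j/R)\widehat g(j)z^j$ and $s_k=z^kS^{*k}g$. Then
$$g-g_R=\frac{s_1+\dots+s_R}R,\qquad z^kS^{*k}g_R=\frac{(R-k)s_k-s_{k+1}-\dots-s_R}R\quad(1\le k<R).$$
The coefficient vectors in $\C^R$ of these $R$ linear forms are mutually orthogonal. The first has norm $R^{-1/2}$ and the others have norm at most $1$. By Bessel's inequality, $R|g-g_R|^2+\mathcal I[g_R]\le\mathcal I[g]$ pointwise. Since
$$\|\phi-g_R\|_\mu^2\le(1+1/R)\big(\|\phi-g\|_\mu^2+R\|g-g_R\|_\mu^2\big),$$
formula \eqref{variational} yields $1-G_\mu\le1-G^R_\mu\le(1+1/R)(1-G_\mu)$.
\end{proof}

Hence $G_\mu$ is compact. Write its eigenvalues, with multiplicity, as $(1+\nu_n(\mu))^{-1}$, $0\le n<N(\mu)$, where $0=\nu_0\le\nu_1\le\cdots$. Put $\nu_n(\mu)=\infty$ for $n\ge N(\mu)$. Given a corresponding orthonormal eigenbasis $(g_n)$, let
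$$M_{np}(\mu):=\langle g_p|zg_n\rangle_\mu,\qquad 0\le n,p<N(\mu).$$
This is the matrix of $V_\mu^*$, where $V_\mu$ is multiplication by $z$ on $H_\mu$. In particular $\|M(\mu)\|\le1$.

\begin{lemma}\label{continuity}
Let $\mu_j\to\mu$ in $\mathcal M$. Then $\nu_n(\mu_j)\to\nu_n(\mu)$ in $[0,\infty]$ for all $n$. For any choice of eigenbases for the $\mu_j$, there are a subsequence and an eigenbasis for $\mu$ such that $M_{np}(\mu_j)\to M_{np}(\mu)$ for all $n,p<N(\mu)$.
\end{lemma}

\begin{proof}
By the Gram--Schmidt process, embed each $H_{\mu_j}$ isometrically in $\ell^2$ so that $z^n$ is sent into the span of the first $n+1$ basis vectors. Along a subsequence, the images of each $z^n$ converge. The limits have the same Gram matrix as the monomials in $L^2(\mu)$, so they define an isometric embedding of $H_\mu$.

Extend all operators by zero to $\ell^2$. By \eqref{galerkin}, $G^R_{\mu_j}\to G^R_\mu$ in norm. By Lemma \ref{fejer}, $G_{\mu_j}\to G_\mu$ in norm. So the eigenvalues converge, and after a further extraction the eigenvectors of index $n<N(\mu)$ converge to an eigenbasis for $\mu$. The contractions $V_{\mu_j}$ converge to $V_\mu$ on each monomial of $H_\mu$, hence strongly on $H_\mu$. This gives the convergence of $M_{np}$. Since the argument applies to every subsequence, the eigenvalues converge along the whole sequence.
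\end{proof}

\begin{lemma}\label{ground}
(i) If $u\in L^2_{r,0}$ is smooth, then $\nu(\mu_u)=\nu(u)$, and $g_n=f_n/f_0$ is an eigenbasis for which $M(\mu_u)=M(u)$.\\
(ii) Every $\mu\in\mathcal M$ is a limit of measures $\mu_{u_j}$ with $u_j\in\mathcal O_{N_j}$ and $N_j\to\infty$.
\end{lemma}

\begin{proof}
(i) The equation $Df_0=\lambda_0f_0+T_uf_0$ shows that $f_0$ is smooth. Let $\mathfrak q(f)=\langle(L_u-\lambda_0)f|f\rangle\ge0$. If $f_0$ vanished at a point $a$ with $|a|\le1$, we could write $f_0=(z-a)f$ with $0\ne f\in C^\infty_+$. Then
$$\mathfrak q(f)+\|f\|^2=\mathfrak q(zf)=\mathfrak q(f_0+af)=|a|^2\mathfrak q(f),$$
which is impossible. Thus $g\mapsto f_0g$ is unitary from $H_{\mu_u}$ onto $L^2_+$, and $f_0\mathcal P$ is dense in the form domain $H^{1/2}_+$. The form $\langle(L_u-\lambda_0)f_0g|f_0g'\rangle$ satisfies \eqref{increment} and vanishes for $g=1$, so it is $\mathcal E_{\mu_u}$. By \eqref{variational}, the unitary map conjugates $G_{\mu_u}$ to $(L_u-\lambda_0+1)^{-1}$.

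(ii) By (F1) and density, it suffices to show that each $\mu\in\mathcal M$ with a smooth positive density is of the form $\mu_u$. Write $d\mu=|f|^2dx/2\pi$ with $f,1/f\in C^\infty_+$. Since $\bar fDf$ has real mean, there is a smooth real $v$ with $\Pi(v|f|^2)=\Pi(\bar fDf)$. Then $\langle L_vf|fg\rangle=0$ for all $g\in\mathcal P$. Hence $L_vf=0$ and $\langle L_v(fg)|fg\rangle=\mathcal E_\mu(g,g)\ge0$. So $f$ is a ground state of $L_v$, and we may take $u=v-\langle v|1\rangle$.
\end{proof}

\section{Birkhoff coordinates and proof of Theorem \ref{main}}\label{proofmain}

We now construct homeomorphisms from $\mathcal M$ onto $\mathcal Z$ and onto $\mathcal S$.

Let $\mu\in\mathcal M$. Approximate it as in Lemma \ref{ground}(ii), and extract a subsequence along which all $e^{i\varphi_n(u_j)}$ converge. Lemmas \ref{matrix}, \ref{continuity} and \ref{ground}(i) show that $\nu(\mu)$ is admissible. They also show that {\em for a suitable eigenbasis and suitable angles with $\varphi_0=0$, the formulas \eqref{M} hold for $M(\mu)$}, for all $n,p<N(\mu)$ and all integers $1\le k\le N(\mu)$. Define
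$$\zeta_k(\mu):=\sqrt{\gamma_k(\mu)}\,e^{i\varphi_k},\qquad1\le k\le N(\mu).$$
The eigenvalues are simple, so $\det M_{<k}$ does not depend on the eigenbasis. By \eqref{vanish} and \eqref{M}, it determines $e^{i\varphi_k}$ whenever $\gamma_k>0$. Hence $\zeta(\mu)$ is a well defined element of $\mathcal Z$, of length $N(\mu)$.

\begin{proposition}\label{verblunsky}
The map $\mu\mapsto\zeta(\mu)$ is a homeomorphism $\mathcal M\to\mathcal Z$, and $\zeta(\mu_u)=\Phi(u)$ for all $u\in L^2_{r,0}$.
\end{proposition}

\begin{proof}
By Lemma \ref{continuity}, $\gamma_k$ and $\det M_{<k}$ are continuous at $\mu$ for $k\le N(\mu)$. So the map is continuous. The identity $\zeta(\mu_u)=\Phi(u)$ holds on each $\mathcal O_N$, and therefore on $L^2_{r,0}$. The range is compact and contains the dense set $h^{1/2}_+$, so it is all of $\mathcal Z$.

By \eqref{vanish}, the matrix in \eqref{M} does not depend on those $\varphi_k$ for which $\gamma_k=0$. Thus $\zeta(\mu)$ determines $M$. As $g_0$ is constant, $M$ determines the moments $\int\bar z^kd\mu=(M^k)_{00}$, $k\ge0$. The map is therefore a continuous bijection between compact metrizable spaces.
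\end{proof}

For ${\rm Im}\,t>0$ the operator $E_t={\rm diag}\,(e^{it(2\nu_n+1)})_{n<N(\mu)}$ is of trace class. For $k\ge1$ put
\begin{equation}\label{cycles}
\psi_k(t;\mu):=\Tr(E_tM)^k=\sum_{n_1,\dots,n_k}\ \prod_{l=1}^ke^{it(2\nu_{n_l}+1)}M_{n_ln_{l+1}},\qquad n_{k+1}:=n_1 .
\end{equation}
This function is holomorphic in $t$ and independent of the eigenbasis. Since $\nu_n\ge n$ and $|M_{np}|\le1$, Lemma \ref{continuity} and dominated convergence show that it is continuous in $\mu$. H\"older's inequality for Schatten norms gives, for $t\in\R$ and $\tau>0$,
\begin{equation}\label{universal}
|\psi_k(t+i\tau;\mu)|\le\sum_{n\ge0}e^{-k\tau(2n+1)}=\frac1{2\sinh k\tau}\le\frac1{2k\tau}.
\end{equation}
For $\chi\in C_c^\infty(\R)$, the $\tau$--derivative of $\int\psi_k(t+i\tau)(\chi+i\tau\chi')\,dt$ is $\int\tau\psi_k(t+i\tau)\chi''dt$. As usual (cf. \cite[Theorem 3.1.11]{Ho}), it follows that $\psi_k$ has a boundary value in $\mathcal D'(\R)$, namely
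\begin{equation}\label{boundary}
\langle\psi_k(\cdot+i0),\chi\rangle=\int_\R\psi_k(t+i)(\chi+i\chi')\,dt-\int_0^1\!\!\int_\R\tau\psi_k(t+i\tau)\chi''\,dt\,d\tau .
\end{equation}
By \eqref{universal}, this boundary value satisfies the bound in (S3). We may thus define
$$U_\mu:=2\,{\rm Re}\sum_{k\ge1}\psi_k(t+i0;\mu)\,e^{ikx}\in\mathcal D'(\R\times\T).$$

\begin{proposition}\label{solutions}
The map $\mu\mapsto U_\mu$ is continuous and one to one, and $U_{\mu_u}=U_u$ for all $u\in L^2_{r,0}$.
\end{proposition}

\begin{proof}
Continuity follows from \eqref{universal}, \eqref{boundary} and dominated convergence.

Let $u\in\mathcal O_N$. By \eqref{vanish}, $M_{np}=0$ whenever $n\ge N$ and $p\le n$. In a term of \eqref{cycles}, the largest index is followed by one that is not larger. So only indices less than $N$ contribute, and $U_{\mu_u}=U_u$ by \eqref{trace}. This identity extends to $L^2_{r,0}$ by the continuity of the flow and (F1).

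It remains to recover $\zeta(\mu)$ from $U_\mu$. A holomorphic function is determined by its boundary value, so $U_\mu$ determines all $\psi_k$. By Newton's identities it then determines the traces of the exterior powers of $E_tM$,
$$\Theta_k(t)=\sum_{\#I=k}\det(M_{np})_{n,p\in I}\ \exp\Big(it\sum_{n\in I}(2\nu_n+1)\Big),\qquad\Theta_0=1 .$$
These Dirichlet series converge absolutely for ${\rm Im}\,t>0$ and have finitely many frequencies below any bound. After equal frequencies are grouped, their coefficients are therefore determined as well.

Let $\Omega_k^*$ be the lowest frequency of $\Theta_k$ with a nonzero coefficient, and $\Omega_k^*=\infty$ if $\Theta_k=0$. The smallest possible frequency is $\Omega_k$. It comes only from $I=\{0,\dots,k-1\}$, and its coefficient is $\det M_{<k}$. By \eqref{vanish} and \eqref{M},
\begin{equation}\label{newton}
\Omega_k^*\ge\Omega_k,\quad\text{with equality if and only if }k=0\text{ or }\gamma_k>0 .
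\end{equation}
Let $K\le\infty$ be the supremum of the indices for which equality holds. If $k>K$, the largest element of $I$ is at least $K$, and the corresponding row of the minor vanishes by \eqref{vanish}. So $K=\sup\{k:\Theta_k\ne0\}$ is determined by $U_\mu$.

On the integers $0\le k\le K$, the sequence $\Omega_k-k^2$ has second differences $2\gamma_k$. It is thus convex, and affine between consecutive indices of equality in \eqref{newton}. Consequently it is the greatest convex minorant of $\Omega^*_k-k^2$. This determines $\Omega_k$ and $\det M_{<k}$ for $k\le K$, and hence $\zeta_k$ for $k<K$.

If $K=0$ or $K=\infty$ we are done. Otherwise $\nu_j=\nu_K+j-K$ for $j\ge K$, and the product defining $\rho_K$ telescopes:
$$|\det M_{<K}|^2=\prod_{n<K}\Big(1-\frac1{\nu_K-\nu_n}\Big).$$
The right side is strictly increasing in $\nu_K\in(\nu_{K-1}+1,\infty]$. So $\zeta_K$ is determined too. By Proposition \ref{verblunsky}, $U_\mu$ determines $\mu$.
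\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{solutions}, $\mu\mapsto U_\mu$ is a homeomorphism from $\mathcal M$ onto a compact subset of $\mathcal D'(\R\times\T)$. By Lemma \ref{ground}(ii), the solutions $U_u$ are dense in this subset, which is therefore $\mathcal S$. Put $\Phi(U_\mu):=\zeta(\mu)$. By Proposition \ref{verblunsky} this is a homeomorphism extending the Birkhoff map, and (S2) holds. The bound (S3) was proved above. Both sides of (S1) are continuous in $U$, because $\Omega_n$ involves only $\zeta_1,\dots,\zeta_{n-1}$. So (S1) follows from (F3) by density.
\end{proof}

\section{Renormalization of the Lax operator}\label{renormalization}

This section is deterministic. For smooth $u\in L^2_{r,0}$ let $h_u:=\sum_{n\ge1}\widehat u(n)z^n/n$.

\begin{proposition}\label{criterion}
Let $v_j\in L^2_{r,0}$ be smooth and let $\alpha_j\in\R$. Assume that $h_{v_j}$ converges in $C^{2/5}(\T)$ and that $\mathcal I[h_{v_j}]-\alpha_j$ converges in $H^{-1/3}$. Then $\lambda_0(v_j)+\alpha_j$ converges in $\R$ and $\Phi(v_j)$ converges in $\mathcal Z$.
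\end{proposition}

\begin{proof}
For smooth $u$ put $h=h_u$, $F=e^h$ and $w=|F|^2$, and write $\mathcal E_w$ for the form of the measure $w\,dx/2\pi$. We claim that
\begin{equation}\label{gauge}
\langle L_u(Fg)|Fg'\rangle=\mathcal E_w(g,g')-\langle\mathcal I[F]g|g'\rangle .
\end{equation}
Both sides satisfy \eqref{increment}, so it is enough to take $g=1$ and $g'=z^k$. Since $DF=(\Pi u)F$, the left side is then
$$-\langle\overline{\Pi u}\,F|z^kF\rangle=-\langle F|z^kDF\rangle=-\widehat{\mathcal I[F]}(k)$$
by \eqref{localF}. This proves \eqref{gauge} on $\mathcal P$, and by density on $H^{1/2}_+$.

By \eqref{local}, $\mathcal I[F]=w\,(\mathcal I[h]+r[h])$, where
$$r[h](x)=\frac1{2\pi}\int_0^{2\pi}\frac{\phi(h(y)-h(x))}{|e^{iy}-e^{ix}|^2}\,dy,\qquad\phi(a)=|e^a-1|^2-|a|^2 .$$
On bounded sets, $|\phi(a)-\phi(b)|\le C(|a|+|b|)^2|a-b|$. As $|x-y|^{6/5-2}$ is integrable, $r$ is continuous from $C^{2/5}$ to $L^\infty$.

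Apply this to $u=v_j$, and put $Y_j=\mathcal I[h_{v_j}]-\alpha_j+r[h_{v_j}]$. For $\kappa>0$, the operator $A_j=T_{\overline{F_j}}(L_{v_j}+\alpha_j+\kappa)T_{F_j}$ has the form
$$\mathcal E_{w_j}(g,g')+\kappa\langle w_jg|g'\rangle-\langle w_jY_jg|g'\rangle .$$
Here $Y_j$ converges in $H^{-1/3}$, and $w_j$ converges in $C^{2/5}$ to a positive function. The form $\mathcal E_w$ is linear in $w$. Since $\mathcal I[g]$ has mean $\langle Dg|g\rangle$,
$$|\mathcal E_w(g,g')|\le\|w\|_{L^\infty}\|g\|_{1/2}\|g'\|_{1/2},\qquad\mathcal E_w(g,g)\ge(\min w)\langle Dg|g\rangle .$$
The standard product rules $H^{5/12}\cdot H^{5/12}\subset H^{1/3}$ and $C^{2/5}\cdot H^{1/3}\subset H^{1/3}$ give
$$|\langle wYg|g'\rangle|\le C\|w\|_{C^{2/5}}\|Y\|_{-1/3}\|g\|_{5/12}\|g'\|_{5/12}.$$
Hence the operators $A_j:H^{1/2}_+\to H^{-1/2}_+$ converge in norm. As $5/12<1/2$, they are uniformly coercive for a fixed large $\kappa$. It follows that the positive operators
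$$(L_{v_j}+\alpha_j+\kappa)^{-1}=T_{F_j}A_j^{-1}T_{\overline{F_j}}$$
converge in norm on $L^2_+$ to a compact injective operator. In particular $\lambda_0(v_j)+\alpha_j$ has a finite limit. The top eigenvalue of the limit operator is simple, because $\lambda_1\ge\lambda_0+1$. So $|f_0(\cdot,v_j)|^2$ converges in $L^1$, and Proposition \ref{verblunsky} completes the proof.
\end{proof}

\section{Gaussian measures on the finite gap manifolds}\label{gaussian}

From now on $\zeta$ has law $\G$, and $u_N\in L^2_{r,0}$ is the potential with coordinates $(\zeta_1,\dots,\zeta_N,0,\dots)$. The goal of this section is to estimate $u_N$ uniformly in $N$.

Let $\mathcal V_N$ be the set of potentials $u\in L^2_{r,0}$ with
$$p_n:=\widehat u(n)=q_1^n+\dots+q_N^n\quad(n\ge1),\qquad r:=\max|q_j|<1 .$$
The coefficients of $Q=\prod(1-q_jz)$, or equivalently $p_1,\dots,p_N$, identify $\mathcal V_N$ with an open subset of $\C^N$. In it, $\mathcal U_N$ has full measure. By (F2) and (F4), the law of $u_N$ is a constant multiple of
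$$e^{-\mathcal N/\sigma^2}\omega^N,\qquad\mathcal N:=\sum_{n\ge1}|p_n|^2 .$$
The function $u+N$ is a sum of Poisson kernels, so $2\mathcal N+N^2=\|u+N\|^2\ge(1+r^2)/(1-r^2)$. Thus $\mathcal N$ is proper on $\mathcal V_N$, and $(1-r)^{-1}$ has finite moments of all orders. Together with $|p_n|\le Nr^n$, this justifies the interchanges of sums and expectations below.

The map $u\mapsto(x_n)_{n\ge1}$, $x_n=p_n/\sqrt n$, is a holomorphic immersion of $\mathcal V_N$ in $\ell^2$, and $\omega=i\sum dx_n\wedge d\bar x_n$. Let $P=(P_{lj})_{l,j\ge1}$ be the orthogonal projection of $\ell^2$ onto the tangent space. It has rank $N$.

\begin{lemma}\label{stein}
For every polynomial $F$ in finitely many $p_l,\bar p_l$ and every $j\ge1$,
\begin{equation}\label{ibp}
\E[F\,\bar p_j]=\sigma^2\sum_{l\ge1}\sqrt{l/j}\ \E\big[P_{lj}\,\partial_{p_l}F\big].
\end{equation}
In particular $\E|p_j|^2=\sigma^2\E P_{jj}\le\sigma^2$.
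\end{lemma}

\begin{proof}
Let $V$ be the complex vector field on $\mathcal V_N$ with $Vx_l=P_{lj}$ and $V\bar x_l=0$ for all $l$. Then $\iota_V\omega=i\sum_lP_{lj}\,d\bar x_l=i\,d\bar x_j$ is closed, so $V$ preserves $\omega^N$. Since $\mathcal V_N$ is translation invariant, the vector $(lx_l)_l$ is tangent to it. Hence $V\mathcal N=\sum_lP_{lj}\,l\bar x_l=j\bar x_j$. For $\chi\in C^\infty_c(\R)$ with $\chi(0)=1$ we have
$$\int_{\mathcal V_N}V\big(\chi(\e\mathcal N)\,F\,e^{-\mathcal N/\sigma^2}\big)\,\omega^N=0 .$$
The functions $F$, $VF$ and $V\mathcal N$ are bounded. Letting $\e\to0$ gives $\sigma^2\E[VF]=\E[F\,j\bar x_j]$, which is \eqref{ibp}.
\end{proof}

Let $P^0$ be the projection onto the first $N$ coordinates. Put $\Delta=P-P^0$ and $\eta_n=\E|\Delta_{nn}|$. The $n$th column of $\Delta$ is that of $P$ or of $P-1$. Therefore
\begin{equation}\label{column}
\E\sum_l|\Delta_{ln}|^2=\eta_n .
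\end{equation}
In what follows $R$ runs over $1,2,4,\dots$, and $I_R$ is the set of integers in $[R,2R)$.

\begin{lemma}\label{defect}
One has $\sum_n|n-N|\,\eta_n\le4\sigma^2N$ and $\sum_{n\in I_R}\eta_n\le C\sqrt R$. For fixed $n$, $\eta_n\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $B$ be the contraction of $\ell^2$ given by $(Bx)_n=\sqrt{n/(n+1)}\,x_{n+1}$. Almost surely the $q_j$ are distinct. The range of $P$ is then spanned by the vectors $(\sqrt n\,q_j^{n-1})_n$, which are eigenvectors of $B$ with eigenvalues $q_j$. Hence $\Tr(B^bP)=p_b$ for $b\ge1$. After complex conjugation this reads
$$\sum_{a\ge1}\sqrt{a/(a+b)}\ P_{a,a+b}=\bar p_b .$$
Apply \eqref{ibp} with $F=p_ap_b$ and $j=a+b$, and sum over $a,b\ge1$. We get
$$\frac13\E\langle u_N^3|1\rangle=2\,{\rm Re}\sum_{a,b}\E[p_ap_b\bar p_{a+b}]=4\sigma^2\sum_b\E|p_b|^2=4\sigma^4N .$$
Now take expectations in \eqref{energy} and drop the last sum there. Since $\E\gamma_n(u_N)=\sigma^2/n$ for $n\le N$, we obtain $\E\sum_nn\Delta_{nn}\le4\sigma^2N$. Moreover $\sum_n\Delta_{nn}=0$ and $(n-N)\Delta_{nn}\ge0$. This proves the first assertion.

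It implies that $\sum_{n\le N/2}\eta_n\le8\sigma^2$. Treating separately the indices with $|n-N|\le\sqrt N$, we also find $\sum_n\eta_n\le C\sqrt N$. These two bounds give the second assertion, for $4R\le N$ and for $4R>N$ respectively.

Finally let $n\le m\le N$, and let $f$ be the $n$th column of $1-P$, so that $\|f\|_{\ell^2}^2=1-P_{nn}$. The kernel of $P$ is invariant under $B^*$. So $(B^*)^{m-n}f$ lies in it, and its $m$th entry is at most $\|f\|_{\ell^2}\sqrt{1-P_{mm}}$ in modulus. That entry equals $\sqrt{n/m}\,\|f\|_{\ell^2}^2$. Hence $n\eta_n\le m\eta_m$, and
$$n\eta_n\sum_{n\le m\le N/2}\frac1m\le8\sigma^2 .$$
The last assertion follows.
\end{proof}

We next estimate the quantities in Proposition \ref{criterion}. By \eqref{localF}, $h_u=\sum_Rh^R$ and $\mathcal I[h_u]-c_N=\sum_RY^R$, where $Y^R$ is real and
$$h^R=\sum_{n\in I_R}\frac{p_n}nz^n,\qquad\widehat{Y^R}(k)=\sum_{n\in I_R}\frac{p_{n+k}\bar p_n-\sigma^2P^0_{n+k,n}}{n+k}\quad(k\ge0).$$
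Put also $A_R=\sum_{n\in I_R}|p_n|^2$.

\begin{lemma}\label{moments}
For $u=u_N$, and also for truncated white noise $u=\xi_N$,
$$(\E A_R^m)^{1/m}\le\sigma^2(R+2m)\quad\forall\,m\in\N,$$
$$\E\|h^R\|_{C^{2/5}}\le CR^{-1/20},\qquad\E\|Y^R\|^2_{-1/4}\le CR^{-1/2}.$$
\end{lemma}

\begin{proof}
For $\xi_N$, identity \eqref{ibp} holds with $P=P^0$ by Gaussian integration by parts. So one proof covers both cases. We use repeatedly that the matrix $(\sqrt{l/j}\,P_{lj})_{l,j\in I_R}$ has norm at most $2$.

Apply \eqref{ibp} to $F=A_R^mp_j$ and sum over $j\in I_R$. This gives $\E A_R^{m+1}\le\sigma^2(R+2m)\E A_R^m$, whence the first bound.

In the same way, $\E|h^R(x)|^{2m}\le2m\sigma^2R^{-1}\E|h^R(x)|^{2m-2}$. Thus $\E\|h^R\|_{L^{20}}\le CR^{-1/2}$. Bernstein's inequality $\|h^R\|_{C^{2/5}}\le CR^{2/5+1/20}\|h^R\|_{L^{20}}$ gives the second bound.

For the third, write $y=\widehat{Y^R}(k)$. Apply \eqref{ibp} with $F=\bar y\,p_{n+k}/(n+k)$ and $j=n$, and sum over $n\in I_R$. Since $\partial_{p_l}\bar y=\bar p_{l+k}/(l+k)$ for $l\in I_R$ and vanishes otherwise,
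$$\E|y|^2\le\sigma^2\E|y\,\Sigma_k|+2\sigma^2\sum_{n\in I_R}\frac{\E|p_{n+k}|^2}{(n+k)^2},\qquad\Sigma_k:=\sum_{n\in I_R}\frac{\Delta_{n+k,n}}{\sqrt{n(n+k)}} .$$
Hence $\E|y|^2\le\sigma^4\E|\Sigma_k|^2+4\sigma^4R(R+k)^{-2}$. By the Cauchy--Schwarz inequality, \eqref{column} and Lemma \ref{defect},
$$\sum_{k\ge0}\E|\Sigma_k|^2\le\frac1R\sum_{n\in I_R}\eta_n\le CR^{-1/2}.$$
It remains to note that $\sum_{k\ge0}(1+k)^{-1/2}R(R+k)^{-2}\le CR^{-1/2}$.
\end{proof}

\section{Proof of Theorem \ref{noise} and Theorem \ref{flow}}\label{proofnoise}

Let $U^\zeta\in\mathcal S$ be the element with coordinates $\zeta$, and let $U_N=U_{u_N}$. By Theorem \ref{main}, $U_N\to U^\zeta$ in $\mathcal D'$ for every $\zeta\in\C^\N$. The randomness of the angles improves this convergence.

\begin{proposition}\label{strong}
For $s<-1/2$ and $T>0$, the sequence $U_N$ converges in $L^2(\G;C([-T,T],H^s))$. In particular $U^\zeta\in C(\R,H^s)$ almost surely. The law of $\Psi(\zeta):=U^\zeta(0)$ is $\W$.
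\end{proposition}

\begin{proof}
{\em Step 1: a bound for the coefficients.} The variables $\theta_n=\varphi_{n+1}-\varphi_n$, $n\ge0$, are independent, uniform on $\T$, and independent of the actions $\gamma_n=|\zeta_n|^2$. Put $\nu_n=n+\gamma_1+\dots+\gamma_n$. By Lemma \ref{matrix},
$$\widehat{U_N}(t,k)=\sum_{\mathbf n\in\Z_{\ge0}^k}m^N_{\mathbf n}\prod_{l=1}^ke^{i\theta_{n_l}+it(2\nu_{n_l}+1)} .$$
Here $m^N_{\mathbf n}=\prod_lm_{n_ln_{l+1}}(\nu(u_N))$, with $n_{k+1}=n_1$, if $\max\mathbf n<N$, and $m^N_{\mathbf n}=0$ otherwise. These coefficients depend only on the actions, and each converges as $N\to\infty$.

Let $\e_0=1$ and $\e_n=\min(1,2\gamma_n)$ for $n\ge1$. The factors $j=n\pm1$ of $\pi_{nn}$ show that $\pi_{nn}\le\e_n\e_{n+1}$. Since $|a_ny_n|^2=\pi_{nn}$, identity \eqref{rankone} gives, for $\max\mathbf n<N$,
$$|m^N_{\mathbf n}|^2=\prod_l\frac{\pi_{n_ln_l}}{(\nu_{n_{l+1}}-\nu_{n_l}-1)^2}\le b_{\mathbf n}:=\prod_lb_{n_ln_{l+1}},$$
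where $b_{n,n+1}=4$ and $b_{np}=\e_{n+1}\e_p(p-n-1)^{-2}$ for $p\ne n+1$. The rows of $(b_{np})$ have sums at most $8$. Singling out a position of the largest index, we find
$$\sum_{\max\mathbf n=n}b_{\mathbf n}\le k8^{k-1}\beta_n,\qquad\beta_n:=\sum_{p\le n}b_{np}.$$
We have $\|\e_n\|_{L^4(\G)}\le C/(n+1)$, so $\|\beta_n\|_{L^4(\G)}\le C(n+1)^{-2}$ by independence. Also $\|\nu_n\|_{L^4(\G)}\le Cn$. Consequently
$$\Gamma:=\sum_{n\ge0}\beta_n(2\nu_n+1)^{3/4}\in L^2(\G).$$

{\em Step 2: a fixed Fourier mode.} Let $X=\sum x_{\mathbf n}\prod_le^{i\theta_{n_l}}$ be a finite sum, and let $\E_\theta$ be the average over the angles. At most $k!$ tuples give the same monomial, so $\E_\theta|X|^2\le k!\sum|x_{\mathbf n}|^2$. Applied to $X^2$, this yields $\E_\theta|X|^4\le(2k)!\,(\sum|x_{\mathbf n}|^2)^2$.

The first inequality and dominated convergence show that $\widehat{U_N}(t,k)$ converges in $L^2(\G)$ for every $t$. The second, with $|e^{ia}-e^{ib}|^2\le4|a-b|^{3/4}$, gives
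$$\E\big|\widehat{U_N}(t,k)-\widehat{U_N}(t',k)\big|^4\le(2k)!\,(k^28^k)^2\,\E[\Gamma^2]\,|t-t'|^{3/2}.$$
By Kolmogorov's continuity theorem, the $C^{1/10}[-T,T]$ seminorm $K_{N,k}$ of $\widehat{U_N}(\cdot,k)$ satisfies $\|K_{N,k}\|_{L^4(\G)}\le(2k)^{Ck}$. It follows that $\widehat{U_N}(\cdot,k)$ converges in $L^2(\G;C[-T,T])$.

{\em Step 3: summation over the modes.} Rotating the angles by functions of the actions preserves $\G$. So $U_N(t)$ has the law of $u_N$ for every $t$. Let $A_R(t)=\sum_{k\in I_R}|\widehat{U_N}(t,k)|^2$. For $J$ equally spaced points $t_j\in[-T,T]$,
$$\sup_{|t|\le T}A_R(t)\le2\max_jA_R(t_j)+2(2T/J)^{1/5}\sum_{k\in I_R}K_{N,k}^2 .$$
By Step 2 we can choose $J\le e^m$, with an integer $1\le m\le CR\log(2R)$, so that the last term has expectation at most $1$. By Lemma \ref{moments},
$$\E\max_jA_R(t_j)\le(J\,\E A_R^m)^{1/m}\le e\sigma^2(R+2m).$$
Hence $\E\sup_{|t|\le T}A_R(t)\le CR\log(2R)$. The dyadic sum $\sum_RR^{2s+1}\log(2R)$ is finite for $s<-1/2$. Together with Step 2, this proves the asserted convergence.

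{\em Step 4: the law of the limit.} Let $\xi=\Psi(\zeta)$. For each $n$, $\widehat{u_N}(n)\to\widehat\xi(n)$ in $L^2(\G)$, and by Lemma \ref{moments} in every $L^m(\G)$, $m<\infty$. By \eqref{column} and Lemma \ref{defect}, $P_{lj}\to\delta_{lj}$ in $L^2(\G)$. Passing to the limit in \eqref{ibp}, we see that the variables $p_n=\widehat\xi(n)$ satisfy $\E[F\bar p_j]=\sigma^2\E[\partial_{p_j}F]$ for all polynomials $F$. These relations and their conjugates determine all joint moments, by induction on the degree. They also hold under $\W$, and Gaussian laws are determined by their moments.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noise}]
By Proposition \ref{strong} we may realize white noise as $\xi=\Psi(\zeta)$. We compare its two approximations $\xi_N$ and $u_N$.

The sequence $\mathcal I[h_{\xi_N}]-c_N$ is an $H^{-1/4}$ valued martingale for the filtration generated by $\widehat\xi(1),\widehat\xi(2),\dots$ By Lemma \ref{moments} it is bounded in $L^2$, so it converges almost surely. The real and imaginary parts of $\sum_{n\ge1}\widehat\xi(n)z^n/n$ are Brownian Fourier series, and lie almost surely in $C^\alpha$ for all $\alpha<1/2$. Since the Lebesgue constants grow only logarithmically, the partial sums $h_{\xi_N}$ converge almost surely in $C^{2/5}$.

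For fixed $R$ and $k$, the quantities $h^R$ and $\widehat{Y^R}(k)$ involve finitely many Fourier coefficients. Their values at $u_N$ and at $\xi_N$ therefore have the same limit in probability. Lemma \ref{moments} controls large $R$ uniformly in $N$. Since $1/4<1/3$, it also controls large $k$. Hence, in probability,
$$\|h_{u_N}-h_{\xi_N}\|_{C^{2/5}}+\big\|\mathcal I[h_{u_N}]-\mathcal I[h_{\xi_N}]\big\|_{-1/3}\to0 .$$
The convergence is almost sure along a subsequence $N_j$.

Apply Proposition \ref{criterion} to the sequence $\xi_1,u_{N_1},\xi_2,u_{N_2},\dots$, with the constants $c_1,c_{N_1},c_2,c_{N_2},\dots$ We know that $\Phi(u_N)\to\zeta$, and by (F2) that $\lambda_0(u_N)+c_N\to\Lambda(\zeta)$. So, almost surely,
\begin{equation}\label{limit}
\Phi(\xi_N)\to\zeta,\qquad\lambda_0(\xi_N)+c_N\to\Lambda(\zeta).
\end{equation}
In other words, $\Phi(\Psi(\zeta))=\zeta$ for $\G$--almost every $\zeta$. Since $\Psi$ carries $\G$ to $\W$, the map $\Phi$ is defined $\W$--almost everywhere, carries $\W$ to $\G$, and satisfies $\Psi(\Phi(\xi))=\xi$ almost surely.
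\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
Let $\zeta=\Phi(\xi)$. The solution with initial data $\xi_N$, evaluated at $(t,x+2c_Nt)$, is
$$U_{\xi_N}\big(t,x+2(\lambda_0(\xi_N)+c_N)t\big).$$
By \eqref{limit} and Theorem \ref{main}, it converges in $\mathcal D'$ to $(\mathcal T_t\xi)(x):=U^\zeta(t,x+2\Lambda t)$. By Proposition \ref{strong}, this limit is in $C(\R,H^s)$ and equals $\xi$ at $t=0$. The same formula with $u_N$ in place of $\xi_N$ gives the assertion on finite gap data, by Proposition \ref{strong} and because translations form a strongly continuous group of isometries of $H^s$.

Let $\mathcal R_t\zeta=(e^{it(\Omega_n+2n\Lambda)}\zeta_n)_{n\ge1}$. These maps form a group. They preserve $\G$, since they rotate the angles by functions of the actions. By (S1), $\mathcal T_t\xi=\Psi(\mathcal R_t\zeta)$. Thus $\mathcal T_t\xi$ has law $\W$, and $\Phi(\mathcal T_t\xi)=\mathcal R_t\zeta$ almost surely. The group property follows.
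\end{proof}

\begin{remark}\label{mollify}
Let $\xi^\e$ be the convolution of $\xi$ with a smooth nonnegative approximate identity, with Fourier multipliers $m_n^\e$, and let $c^\e=\sigma^2\sum_{n\ge1}|m^\e_n|^2/n$. For $k\ge0$, the $k$th Fourier coefficient of $\mathcal I[h_{\xi^\e}]-c^\e$ is
$$\sum_{n\ge1}m^\e_{n+k}\overline{m^\e_n}\ \frac{\widehat\xi(n+k)\overline{\widehat\xi(n)}-\sigma^2\delta_{k0}}{n+k}.$$
The terms are orthogonal in $L^2(\W)$. By dominated convergence, $\mathcal I[h_{\xi^\e}]-c^\e$ tends in $L^2(\W;H^{-1/3})$ to the limit of $\mathcal I[h_{\xi_N}]-c_N$. Moreover $h_{\xi^\e}$ and $h_{\xi_N}$ have almost surely the same limit in $C^{2/5}$. Interlacing the two families as above, we see that \eqref{limit} and the convergence in $\mathcal D'$ of Theorem \ref{flow} hold in probability with $(\xi^\e,c^\e)$ in place of $(\xi_N,c_N)$.
\end{remark}

\end{document}
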